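# Invariant metrics of positive Ricci curvature in cohomogeneity two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed manifold with a cohomogeneity-two action of a compact Lie group has an invariant metric of positive Ricci curvature if and only if its fundamental group is finite. We also show that this fails in cohomogeneity three, already for circle actions on $S^4$. These were the two cases left open by the work of Grove and Ziller.

## 1. Introduction

Manifolds are connected and actions are smooth. Let a compact Lie group $G$ act on a closed manifold $M$. The cohomogeneity is $\dim M/G$.

In cohomogeneity zero (Berestovskii [Be]) and one (Grove–Ziller [GZ]), $M$ has an invariant metric with $\mathrm{Ric}>0$ exactly when $\pi_1(M)$ is finite. Grove and Ziller observed that this fails in cohomogeneity at least four. Cohomogeneities two and three are recorded as open in [BW2, §1]. We settle both.

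**Theorem A.** *Let a compact Lie group $G$ act with cohomogeneity two on a closed manifold $M$. Then $M$ has a $G$-invariant metric of positive Ricci curvature if and only if $\pi_1(M)$ is finite.*

**Theorem B.** *There are circle actions on $S^4$ that preserve no metric of nonnegative Ricci curvature.*

To my knowledge, the best previous results towards Theorem A are the following.

- Searle and Wilhelm [SW] obtain an invariant metric with $\mathrm{Ric}>0$ when the principal orbits have finite fundamental group and the quotient metric has $\mathrm{Ric}\ge1$. If the quotient is a polygon, Gauss–Bonnet then allows at most three corners.
- Gilkey, Park and Tuschmann [GPT] treat free actions. Bechtluft-Sachs and Wraith [BW1] treat asystatic actions whose singular orbits are fixed points.
- For tori, Bazaikin and Matvienko [BM] treat simply connected four-manifolds. Corro and Galaz-García [CG] give higher-dimensional examples invariant under a subtorus. Reiser [R] obtains fully invariant metrics on an infinite family in every dimension, including all 2-connected manifolds with such an action.

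Theorem A has no hypothesis on the group, the orbits or the quotient.

**Method.** The key idea comes from Cavenaghi, e Silva and Sperança [CSS, Proposition 3.4]. Under a Cheeger deformation, the O'Neill term blows up at a singular orbit in the directions moved by the isotropy representation.

We let the deformation parameter vary over the orbit space. A uniform version of their estimate (Lemma 3.2) shows that the blow-up absorbs the negative curvature created by a crease of this parameter along the singular set. As a result, the quotient only needs positive *weighted* curvature, and the weight need not be smooth on $M$. Section 4 constructs such weights on every polygon. We also use the limit horizontal spaces of [CSS] and a conformal correction in the spirit of [SW].

Theorem B adapts a branched-cover argument that Grove and Wilking [GW] used for sectional curvature.

## 2. The orbit space

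Necessity in Theorem A is Myers' theorem. For sufficiency, replace $M$ by its universal cover and $G$ by the compact group of all lifts of its transformations. This group contains the deck group. So we assume that **$M$ is simply connected and $G$ acts effectively**.

Let $G_0$ be the identity component. The finite group $\Gamma=G/G_0$ acts on $B=M/G_0$. Fix an $\mathrm{Ad}(G)$-invariant inner product $Q_0$ on $\mathfrak g$, and write $Z^*$ for the action field of $Z\in\mathfrak g$.

Let $H\subset G_0$ be a principal isotropy group and $\mathfrak z$ the centre of $\mathfrak g$. Put
$$\mathfrak s=[\mathfrak g,\mathfrak g]+\mathfrak h,\qquad \mathfrak a=\mathfrak s^\perp=\mathfrak z\cap\mathfrak h^\perp,\qquad N=\dim\mathfrak s/\mathfrak h .$$
The ideals $\mathfrak s,\mathfrak a$ are independent of $H$ and $\mathrm{Ad}(G)$-invariant, and $\mathfrak a\cong H_1(G_0/H;\mathbb R)$. If $N=0$, then $\mathfrak h$ is an ideal, so $\mathfrak h=0$ and $\mathfrak g=\mathfrak a$.

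Until Section 5, assume that there is a singular orbit. By [Br, Theorem IV.8.6], there are then no exceptional $G_0$-orbits, $B$ is a disc, and $\partial B$ is the image of the singular set $\Sigma$.

A cohomogeneity-two orthogonal representation of a connected compact group is polar, with a Weyl chamber as quotient. The other components of an isotropy group cannot reflect this chamber, since that would create exceptional orbits. So at a singular point, the quotient of the slice $E$ is a wedge $\{0\le\arg z\le\pi/k\}\subset\mathbb C$.

- The finitely many points of $B$ with $k\ge2$ are the *corners*. There $\dim E\ge4$.
- The components of the rest of $\partial B$ are the *edges*. Over an edge, the isotropy group $K\subset G_0$ acts transitively on the unit normal sphere $K/H=S^l$ of $\Sigma$, where $l\ge1$.

The projection $\mathfrak k\to\mathfrak a$ factors through $\mathfrak k/(\mathfrak h+[\mathfrak k,\mathfrak k])\cong H_1(S^l;\mathbb R)$. For the $i$-th edge, its image is therefore $\mathbb R\lambda_i$, where $\lambda_i$ is zero or a $Q_0$-unit vector.

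**Lemma 2.1.** *The $\lambda_i$ span $\mathfrak a$.*

*Proof.* The principal part of $M$ is homotopy equivalent to $G_0/H$. The kernel of the map from its first homology to $H_1(M)=0$ is generated by the meridians of the codimension-two strata. These are the circles $K/H$, whose classes are multiples of the $\lambda_i$. ∎

Fix an invariant background metric on $M$ that is induced by $Q_0+|dw|^2$ on a tube $G\times_{G_p}E$ over each corner. This makes $B$ a Riemannian orbifold, flat near the corners. Along an edge we use Fermi coordinates $(y,r)$, where $r$ is the distance to the edge. Smooth orbifold functions are even in $r$. We call a function *smooth up to the edges* if it is smooth in $(y,r)$ for $r\ge0$, with no parity condition.

A *weight* is a $\Gamma$-equivariant family, parametrized by $B$, of inner products
$$Q=f^2Q_0|_{\mathfrak s}\oplus a$$
on $\mathfrak g=\mathfrak s\oplus\mathfrak a$. Let $\bar g$ be a metric on $B$ with Gauss curvature $\kappa$. Put $V=f^N\sqrt{\det a}$ and $\Delta_V=\Delta+\langle\nabla\log V,\nabla\,\cdot\,\rangle$. With $\alpha$ indexing an orthonormal frame, define
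$$\mathcal R_B(X,X)=\kappa|X|^2-\operatorname{Hess}\log V(X,X)-N(X\log f)^2-\tfrac14\operatorname{tr}\big((a^{-1}\partial_Xa)^2\big),$$
$$\mathcal R_{\mathfrak a}=-\tfrac12\Delta_Va+\tfrac12\sum_\alpha(\partial_\alpha a)\,a^{-1}(\partial_\alpha a).$$

**Definition.** A $\Gamma$-invariant smooth orbifold metric $\bar g$ and a weight $Q$ form an *admissible pair* if the following hold.

- **(A1)** Off the corners, $Q$ is smooth up to the edges, and $\mathcal R_B$ and $\mathcal R_{\mathfrak a}$ are positive definite.
- **(A2)** On the $i$-th edge, $(\partial_ra)(U,U)\le0$ whenever $a(U,\lambda_i)=0$. Equivalently, $\partial_r(a^{-1})\ge0$ on the annihilator of $\lambda_i$ in $\mathfrak a^*$.
- **(A3)** Near each corner, $\bar g=e^{2u(|z|^2)}|dz|^2$ with $u$ smooth and $\kappa>0$. Moreover $Q$ is a smooth function of $|z|^2$ whose derivative at $0$ is negative definite.

**Lemma 2.2.** *Such a metric $\bar g$ is the quotient of a $G$-invariant metric $g$ on $M$ that has positive sectional curvature on all planes in the slices at points over corners.*

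*Proof.* Over a corner, use the metric on $G\times_{G_p}E$ induced by $Q_0+e^{2u(|w|^2)}|dw|^2$. O'Neill's formula gives the curvature assertion. Over a small interior disc, use a product metric.

Near an edge point, $M$ has the form $I\times(G_0\times_KD^{l+1})$, with background coordinates $y'\in I$ and $r'=|w|$. Write $\bar g=dr^2+J^2dy^2$ in its own Fermi coordinates. The functions $y$ and $r/r'$ are smooth and even in $r'$. So $(y',w)\mapsto(y,(r/r')w)$ induces an equivariant local diffeomorphism. Pull back the sum of $J^2dy^2$ and the metric induced by $Q_0+|dw|^2$.

The quotient cometric is the restriction of the cometric to the annihilator of the orbits, so it depends linearly on the cometric. We may therefore patch the local cometrics by an invariant partition of unity and average over $G$. ∎

## 3. Cheeger deformation with a creased parameter

**Proposition 3.1.** *If an admissible pair exists, then $M$ has a $G$-invariant metric with $\mathrm{Ric}>0$.*

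Fix $g$ from Lemma 2.2. In this section, constants $c,C>0$ do not depend on the point, the tangent vector or the small parameter $\varepsilon$. By continuity, it suffices to prove uniform curvature bounds at principal points.

### 3.1. The curvature formula

Let $\widetilde Q$ be a weight that is smooth on $M$, and put $h=\varepsilon^2\widetilde Q$. Give $M\times G_0$ the metric $g+h_x$, where $h_x$ is bi-invariant on $\{x\}\times G_0$. The action $b\cdot(x,b')=(bx,b'b^{-1})$ is free and isometric. So $(x,b')\mapsto b'x$ is a Riemannian submersion onto a metric $g_\varepsilon$ on $M$. Its cometric is $g^{-1}$ plus the image of $h^{-1}$ under $Z\mapsto Z^*$, so it is $G$-invariant.

At $(x,1)$ the vertical vectors are the values $\hat Z=(Z^*,-Z)$ of Killing fields. A vector $(Y,U)$ is horizontal exactly when
$$g(Y,Z^*)=h(U,Z)\quad\text{for all }Z\in\mathfrak g.\tag{1}$$
Unmarked norms and orthogonal complements in $\mathfrak g$ refer to $h_x$.

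Let $v=(Y,U)$ be a horizontal unit vector, and let $e_i=(Y_i,U_i)$ be an orthonormal basis of the horizontal space. Let $A$ be the O'Neill tensor. Then
$$\mathrm{Ric}_{g_\varepsilon}(v,v)=\mathcal P+\sum_i\mathcal T(v,e_i),\qquad \mathcal P=\sum_i\Big(\tfrac14|[U,U_i]|^2+3|A_ve_i|^2\Big).\tag{2}$$
Here, for $e=(Y',U')$ and $S_Y=\frac12h^{-1}\partial_Yh$,
$$\begin{aligned}\mathcal T(v,e)={}&R^g(Y,Y',Y',Y)\\&-\tfrac12\big[\nabla^2_{Y,Y}h(U',U')-2\nabla^2_{Y,Y'}h(U,U')+\nabla^2_{Y',Y'}h(U,U)\big]\\&+|S_YU'+S_{Y'}U|^2-4h(S_YU,S_{Y'}U')\\&+\sum_j\big[h(S_jU,U')^2-h(S_jU,U)h(S_jU',U')\big],\end{aligned}\tag{3}$$
where $j$ indexes a $g$-orthonormal frame. This is O'Neill's formula together with the coordinate formula for the curvature of $g+h_x$, taken in normal coordinates on $M$ and exponential coordinates on $G_0$.

If $\widetilde Q$ is uniformly positive and bounded in $C^1$, the same Christoffel symbols give
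$$-\langle A_ve,\hat Z\rangle=\langle\nabla_v\hat Z,e\rangle=g(\nabla_YZ^*,Y')+\tfrac12h([U,U'],Z)+O(\varepsilon|Z|_{Q_0})\tag{4}$$
for every horizontal unit vector $e$.

### 3.2. The corners

Near the corner orbits $Q$ is smooth on $M$, and we take $\widetilde Q=Q$ there. We claim that there are $c_0>0$ and an invariant neighbourhood $\mathcal U$ of these orbits such that
$$\mathrm{Ric}_{g_\varepsilon}\ge c_0\quad\text{on }\mathcal U\text{ for all small }\varepsilon.\tag{5}$$

Consider sequences with $\varepsilon\to0$ and principal points converging to a point $p$ over a corner. Identify $(\mathfrak g,h)$ with $(\mathfrak g,Q)$ by scaling, so that (3) no longer involves $\varepsilon$. Along a subsequence, the horizontal spaces and the vectors $v$ converge. By (1), the limit space lies in $E\oplus\mathfrak g$. It contains an orthonormal pair $(X_1,0),(X_2,0)$, obtained from the normal planes of the principal orbits.

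At $p$ we have $S=0$. By (A3), $-\frac12\nabla^2Q$ is a positive definite form on $E\otimes\mathfrak g$. Hence, on the limit space,
$$\mathcal T(v,e)\ge c\big(|Y\wedge Y'|^2+|Y\otimes U'-Y'\otimes U|^2\big).$$
All terms of $\sum_i\mathcal T(v,e_i)$ are nonnegative in the limit, and the two terms $(X_\alpha,0)$ contribute at least $c$. Since $\mathcal P\ge0$, this proves (5).

Shrink $\mathcal U$ so that $Q$ is smooth near its closure.

### 3.3. The edges

Put
$$r=\operatorname{dist}(\cdot,\Sigma),\qquad s=\sqrt{r^2+\varepsilon^2},\qquad\beta=\varepsilon^2/s^3.$$
Choose a thin invariant tube $\mathcal N$ around a relatively compact open part of the edge strata that contains $\Sigma\setminus\mathcal U$.

Locally extend $Q$ to $r<0$ and split it into even and odd parts. Smooth even functions are smooth functions of $r^2$. A partition of unity and averaging therefore give
$$Q=Q'+rQ'',$$
where $Q',Q''$ are smooth on $M$, equivariant, and of the same block form as $Q$. We may take $Q''$ supported in $\mathcal N\setminus\mathcal U$. On the edges, $Q''=\partial_rQ$. From now on we use
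$$\widetilde Q=Q'+sQ''.$$

Write a point of $\mathcal N$ as $x=\exp_p(rn)$, with $n$ a unit vector in the normal space $\nu_p$ of $\Sigma$. Let $K$ be the isotropy group of $p$. Let $Y^{\mathrm{ang}}$ be the component of $Y$ tangent to the normal sphere $Kx$. Up to $O(r)$, $\operatorname{Hess}(r^2/2)$ is the projection onto $\mathbb R\nabla r\oplus T_x(Kx)$. Hence
$$\operatorname{Hess}s=\mathcal S+O(1),\qquad\mathcal S(Y,Y)=\beta\,dr(Y)^2+s^{-1}|Y^{\mathrm{ang}}|^2.\tag{6}$$
Taking $Z\in\mathfrak k$ in (1) gives $|Y^{\mathrm{ang}}|\le C\min(1,\varepsilon/r)$. Thus every horizontal unit vector satisfies
$$\mathcal S(Y,Y)\le C\beta.\tag{7}$$

We now write (2) as
$$\mathrm{Ric}_{g_\varepsilon}(v,v)=\mathcal P+\mathcal D+\mathcal B.$$
Here $\mathcal D$ is the contribution of the part $\mathcal S\otimes\varepsilon^2Q''$ of $\nabla^2h$, and $\mathcal B$ is the rest of $\sum_i\mathcal T(v,e_i)$. We have $|\mathcal B|\le C$ and $|\mathcal D|\le C\beta$.

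We need one algebraic fact. If $\mathfrak l$ is a subalgebra and $U\in\mathfrak l^\perp$ commutes with $\mathfrak l^\perp$, then $U$ is central. Indeed, $[U,\mathfrak l]$ is both contained in and orthogonal to $\mathfrak l^\perp$. By compactness, for isotropy algebras $\mathfrak l$ and $U\in\mathfrak l^\perp$,
$$\operatorname{dist}(U,\mathfrak z\cap\mathfrak l^\perp)\le C\varepsilon\max\{|[U,W]|:W\in\mathfrak l^\perp,\ |W|=1\}.\tag{8}$$

**Lemma 3.2.** *On $\mathcal N$ we have $\mathcal D\ge-C\sqrt s\,(1+\beta+\mathcal P)$.*

*Proof.* Put $P=\sqrt{1+\mathcal P}$. Identify $T_pM$ with $T_xM$ by radial parallel transport. Let $Z\in\mathfrak k$ with $|Z|_{Q_0}\le1$. Then $|\hat Z|\le Cs$, so (4) gives
$$|g(\nabla_{Y'}Z^*,Y)|\le CsP\,|e|\quad\text{for every horizontal }e=(Y',U').\tag{9}$$
On $\nu_p$, the endomorphism $\nabla Z^*$ equals the isotropy action of $Z$ up to $O(r)$.

First take $e=(\nabla r,0)$. The vectors $Z\cdot n$ span $\nu_p\cap n^\perp$, so
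$$|Y^{\mathrm{ang}}|\le CsP.$$

Next take any unit $Y'\in\nu_p$. Since $Y'$ is orthogonal to the orbit at $p$, (1) completes it to a horizontal vector with $|U'|\le Cr/\varepsilon$. So $|e|\le Cs/\varepsilon$. The vectors $Z\cdot Y'$ span $\nu_p$, and (9) gives
$$|dr(Y)|\le Cs^2P/\varepsilon.$$

By (1), the $\mathfrak k$-component of $U$ satisfies
$$|U^{\mathfrak k}|\le C(r/\varepsilon)|Y^{\mathrm{ang}}|\le Cs^2P/\varepsilon.$$

Now let $W\in\mathfrak k^\perp$ be a unit vector. The functional $h_x(W,\cdot)$ vanishes on $\mathfrak k$. So it equals $Z\mapsto g(Y',Z^*(p))$ for some $Y'$ of length $O(\varepsilon)$. The horizontal vector $(Y',U')$ at $x$ then has $|U'-W|\le Cr$. Therefore $\varepsilon|[U,W]|\le C(\varepsilon P+r)$. Let $U_0$ be the projection of $U$ to $\mathfrak z\cap\mathfrak k^\perp$. Applying (8) to $U-U^{\mathfrak k}$ gives
$$|U-U_0|\le Cs^2P/\varepsilon.$$

Since $\beta s^4/\varepsilon^2=s$, these estimates combine to
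$$\mathcal S(Y,Y)+\beta|U-U_0|^2\le CsP^2.\tag{10}$$

The vector $U_0$ lies in $\mathfrak a$ and is $h_x$-orthogonal to $\lambda_i$. Since $\widetilde Q_x=Q_p+O(s)$, condition (A2) gives $\varepsilon^2Q''(U_0,U_0)\le Cs$. By (7), (10) and Cauchy–Schwarz,
$$\begin{aligned}\mathcal D&\ge-C\Big(\mathcal S(Y,Y)+\sqrt{\beta\,\mathcal S(Y,Y)}+\beta|U-U_0|+\beta s\Big)\\&\ge-C\big(sP^2+\sqrt{\beta s}\,P+\beta s\big).\end{aligned}$$
This proves the lemma. ∎

At a principal point, let $\mathcal H_x$ be the normal plane of the orbit. For a local orthonormal frame $X_1,X_2$ of $\mathcal H$, let $\Omega$ be half the component of $[X_1,X_2]$ tangent to the orbit. Thus $\sec_g(\mathcal H_x)=\kappa-3|\Omega|^2$.

**Lemma 3.3.** *At principal points $x\notin\mathcal U$, we have $\Omega=Z^*(x)$ for some $Z$ with $|Z|_{Q_0}\le C$.*

*Proof.* Only points near an edge need an argument. Use normal exponential coordinates $(u,w)$, with $u\in\Sigma$. The field $\nabla y$ is smooth, tangent to $\Sigma$ along $\Sigma$, and orthogonal to $\nabla r$. Also $r\nabla r=w\cdot\partial_w$. Taylor expansion in $w$ gives
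$$[\nabla r,\nabla y]=r^{-1}[w\cdot\partial_w,\nabla y]=O(1)\partial_u+O(r)\partial_w.$$
The $\mathcal H$-component of this bracket is a bounded multiple of $\nabla y$. So $\Omega$ also has the form $O(1)\partial_u+O(r)\partial_w$.

Write $Z=Z_1+Z_2$ with $Z_1\in\mathfrak k^\perp$ and $Z_2\in\mathfrak k\cap\mathfrak h^\perp$. The $u$-component bounds $Z_1$. The $w$-component then gives $Z_2^*(x)=O(r)$, which bounds $Z_2$. ∎

Decrease $c_0$ so that $\mathcal R_B\ge2c_0\bar g$ and $\mathcal R_{\mathfrak a}\ge2c_0a$ on the image of $M\setminus\mathcal U$.

**Lemma 3.4.** *For each $\sigma>0$ and all small $\varepsilon$, we have $\mathrm{Ric}_{g_\varepsilon}\ge c_0-\sigma\beta$ on $M\setminus\mathcal U$.*

*Proof.* Suppose this fails along a sequence with $\varepsilon\to0$. After passing to a subsequence, either $r$ is bounded below, so that $\mathcal D\to0$, or $s\to0$, so that Lemma 3.2 applies. In both cases
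$$c_0>\mathrm{Ric}_{g_\varepsilon}(v,v)+\sigma\beta\ge(1-o(1))\mathcal P+\mathcal B+\tfrac\sigma2\beta-o(1).\tag{11}$$
So $\mathcal P$ and $\beta$ are bounded. Since $\beta=\varepsilon^{-1}(\varepsilon/s)^3$, it follows that $r/\varepsilon\to\infty$.

Let $\mathfrak h$ be the isotropy algebra at $x$. For $Z\in\mathfrak h^\perp$ we have $|Z^*(x)|\ge cr|Z|_{Q_0}$. By (1), the horizontal space is therefore a graph of slope $O(\varepsilon/r)$ over $\mathcal H_x\oplus\mathfrak h^\perp$. In particular $Y=X+o(1)$ with $X\in\mathcal H_x$. Moreover, (8) with $\mathfrak l=\mathfrak h$ shows that the $\mathfrak s$-component of $U$ tends to zero.

On $\mathcal H_x$, the first and second derivatives that enter $\mathcal B$ differ by $o(1)$ from those of $Q$ on $B$. Sum (3) over orthonormal bases of $\mathcal H_x$ and $\mathfrak h^\perp$, using
$$\operatorname{tr}S_X=X\log V,\qquad\tfrac12\operatorname{tr}(h^{-1}\nabla^2_{X,X}h)=\operatorname{Hess}\log V(X,X)+2\operatorname{tr}S_X^2$$
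for $h=\varepsilon^2Q$, with traces over $\mathfrak h^\perp$. The result is
$$\begin{aligned}\mathcal B&=\mathcal R_B(X,X)+\varepsilon^2\mathcal R_{\mathfrak a}(U^{\mathfrak a},U^{\mathfrak a})-3|\Omega|^2|X|^2+o(1)\\&\ge2c_0-3|\Omega|^2|X|^2-o(1).\end{aligned}$$

Choose the frame so that $X=|X|X_1$. Let $e=(X_2,0)$ and take $Z$ from Lemma 3.3. By (4), $\langle A_ve,\hat Z\rangle=|X||\Omega|^2+o(1)$. Also $|\hat Z|^2=|\Omega|^2+o(1)$. Hence
$$\tfrac13\mathcal P\ge|A_ve|^2\ge2|X|\langle A_ve,\hat Z\rangle-|X|^2|\hat Z|^2=|X|^2|\Omega|^2+o(1).$$
Thus $\mathcal P+\mathcal B\ge2c_0-o(1)$, contradicting (11). ∎

### 3.4. Proof of Proposition 3.1

Choose an invariant cutoff $0\le\chi\le1$, supported in $\mathcal N$ and equal to $1$ near $\Sigma\setminus\mathcal U$. Compute derivatives of $\chi s$ on horizontal lifts. By (6), and because $(\nabla r,0)$ is a horizontal unit vector,
$$|d(\chi s)|_{g_\varepsilon}\le C,\qquad\operatorname{Hess}_{g_\varepsilon}(\chi s)\ge-Cg_\varepsilon,\qquad\Delta_{g_\varepsilon}(\chi s)\ge\chi\beta-C.$$
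For $0<\sigma\le1$, the conformal change formula gives
$$\mathrm{Ric}\big(e^{-2\sigma\chi s}g_\varepsilon\big)\ge\mathrm{Ric}_{g_\varepsilon}+(\sigma\chi\beta-C\sigma)g_\varepsilon .$$
Fix $\sigma$ with $C\sigma<c_0/2$. On $M\setminus\mathcal U$ we have $(1-\chi)\beta\to0$ uniformly as $\varepsilon\to0$. By (5) and Lemma 3.4, the right side is positive definite for small $\varepsilon$. ∎

## 4. Construction of admissible pairs

**Proposition 4.1.** *An admissible pair always exists.*

We start with a positively curved polygon whose angles are close to $\pi$. We then close each angle to $\pi/k$ along a long neck, and let the weight compensate for the negative curvature. The use of a slowly varying neck is inspired by Perelman [Pe].

### Step 1. A polygon with the wrong angles

With the background metric, the double of $B$ is a Riemann sphere, with local coordinate $z^k$ at a corner. The finite group generated by $\Gamma$ and the doubling reflection preserves a round metric in this conformal class. So $B$ is equivariantly identified with a hemisphere.

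At a corner, the centred stereographic coordinate has the form $cz^k+O(|z|^{2k})$ with $c\ne0$. Cut off the remainder by a radial cutoff at a small scale. This is an equivariant change of the identification, $C^1$-small in the coordinate $z^k$. So we may assume the stereographic coordinate equals $cz^k$ near the corner.

Write this coordinate as $e^{t+i\theta}$ with $|\theta|\le\pi/2$. The round metric is $\cosh^{-2}t\,g_0$, where $g_0=dt^2+d\theta^2$. Multiply it by $e^{-2\delta t}$ near each corner, cutting off the exponent further out. Since $t$ is harmonic, the curvature stays positive for a small fixed $\delta\in(0,\frac14)$.

After translating $t$, we have disjoint ends $\{t\le0\}$ on which $|z|$ is proportional to $e^{t/k}$ and the metric is
$$e^{2\varphi_0(t)}g_0,\qquad\varphi_0''<0,\qquad\tfrac12<\varphi_0'<1-\delta.$$
Outside the ends, keep this metric and put $Q=Q_0$. We now modify each end, making the same choices at $\Gamma$-equivalent corners.

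### Step 2. The weight on a neck

Put $\gamma=1-\delta/2$ and $F(\theta)=-\gamma^{-1}\log\cos(\gamma\theta)$. Then $F''=\gamma(1+F'^2)$. For any metric $\bar g=e^{2\varphi(t)}g_0$, in the frame $\partial_t,\partial_\theta$,
$$\operatorname{Hess}_{\bar g}(F-t)=\begin{pmatrix}\varphi'&-\varphi'F'\\-\varphi'F'&F''-\varphi'\end{pmatrix}.$$
The determinant is $\varphi'(\gamma-\varphi')(1+F'^2)$. Put $\gamma_*=k^{-1}\tanh(1/k)<\frac12$. There is then $c_1>0$ such that
$$\operatorname{Hess}_{\bar g}(F-t)\ge c_1g_0\quad\text{whenever }\gamma_*/2\le\varphi'\le1-\delta.\tag{12}$$

Let $F_\pm=F\pm F'(\pi/2)\theta+C_1$, with $C_1$ chosen so that $F_\pm\ge1$. Then $F_\pm'(\mp\pi/2)=0$. Fix $\sigma_0>0$ with $F''\ge2\sigma_0F_\pm$.

Choose a smooth nondecreasing function $b_0$ with these properties:

- it vanishes on $(-\infty,0]$ and is a positive multiple of $e^{-1/t}$ for small $t>0$;
- it equals $1$ on some interval $[L_0,\infty)$;
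- it satisfies $b_0''\ge-\sigma_0b_0$.

To obtain it, let $b_0'/b_0$ equal $t^{-2}$ near $0$, level it off before $t=\frac12$, and then decrease it to zero with slope at least $-\sigma_0$.

Put $L=L_0+5$. For $T>2L$, let $b(t)=b_0(-t)b_0(t+T)$. Choose $0\le\omega\le1$ supported in $[-T+L_0,-L_0]$, equal to $1$ on $I=[-T+L,-L]$, with $|\omega'|\le\gamma/2$. For $\eta>0$, define
$$w_\pm=\eta\Big(\int_t^0\omega+b(t)F_\pm(\theta)\Big)\ge0.$$
These functions extend by zero outside the end and are constant for $t\le-T$. With respect to $g_0$, and with constants independent of $T$ and $\eta$,
$$|\nabla w_\pm|+|\nabla^2w_\pm|\le C\eta,\qquad\Delta w_\pm\ge c|\nabla w_\pm|.\tag{13}$$
Indeed, where $b=1$ we have $\Delta w_\pm=\eta(F''-\omega')\ge\eta\gamma/2$. Elsewhere $\omega=0$ and
$$\Delta w_\pm\ge\eta(b''+2\sigma_0b)F_\pm\ge c\eta(b+|b'|).$$

On the end, define the weight by
$$Q^{-1}=Q_0^{-1}+w_+E_++w_-E_-.$$

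- If $N>0$, let $E_+=E_-=E_{\mathfrak s}$, the cometric of $Q_0|_{\mathfrak s}$.
- If $N=0$, let $E_\pm=\lambda_\pm\otimes\lambda_\pm$, where $\lambda_\pm$ belongs to the edge $\theta=\pm\pi/2$. These are unit vectors, because $0\ne\mathfrak k\subset\mathfrak a$.

In the two cases, $V^{-2}$ equals, respectively,
$$(1+w_++w_-)^N,\qquad(1+w_+)(1+w_-)-Q_0(\lambda_+,\lambda_-)^2w_+w_-.$$
At $w_+=w_-=w$, the two derivatives $-\partial\log V/\partial w_\pm$ have a common value $\mu(w)>0$. Since $V\to0$ as $w\to\infty$, we have $\int_0^\infty\mu=\infty$.

Fix $\tau$ with $c_1\int_0^\tau\mu>1$, and set $T=\tau/\eta$. Constants may now depend on $\tau$, but not on $\eta$.

### Step 3. The metric on a neck

Let $\varphi=\varphi_0$ for $t\ge-L$. For $t\le-T+L$, let
$$\varphi=\mathrm{const}-\log\cosh\frac{t+T-L-1}{k}.$$
On this part, $\bar g=e^{2\varphi}g_0$ is a multiple of $(1+c|z|^2)^{-2}|dz|^2$ with $c>0$, as (A3) requires. Also $\varphi'(-T+L)=\gamma_*$.

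Across $I$, the function $\varphi'$ must increase by less than $1$. For small $\eta$ we have $\int_Ic_1\eta\mu(\eta|t|)\,dt>1$. So we can interpolate smoothly, subject to
$$\gamma_*/2\le\varphi'\le1-\delta,\qquad\varphi''\le c_1\eta\,\mu(\eta|t|)\quad\text{on }I.$$
This determines the additive constant above.

On $I$ we have $w_\pm=\eta|t|+O(\eta)$ and $w_++w_-=2\eta(F-t)+\mathrm{const}$. Since $\kappa\bar g=-\varphi''g_0$, (12) and (13) give
$$\mathcal R_B=-\varphi''g_0+2\eta\mu(\eta|t|)\operatorname{Hess}_{\bar g}(F-t)+O(\eta^2)\ge\big(c_1\eta\min_{[0,\tau]}\mu-C\eta^2\big)g_0.$$
On $[-T,0]\setminus I$ we have $-\varphi''\ge c$, while all other terms of $\mathcal R_B$ are $O(\eta)$. Off the necks $[-T,0]$, the weight is locally constant and $\kappa>0$. Hence $\mathcal R_B>0$ on all of $B$ for small $\eta$.

Let $m$ be the number of edges plus twice the number of corners. Since $|\nabla\log V|_{g_0}\le C\eta$, (13) also gives, for small $\eta$,
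$$\Delta_Vw_\pm-m|\nabla w_\pm|^2\ge c'|\nabla w_\pm|\tag{14}$$
with $c'>0$, computed in $g_0$. Fix such an $\eta$. The necks are compact and $\bar g$ is conformal to $g_0$, so (14) holds for $\bar g$ with another $c'>0$.

The construction is $\Gamma$-equivariant, since the reflection $\theta\mapsto-\theta$ interchanges $w_+$ and $w_-$.

### Step 4. Strict positivity on $\mathfrak a$

For each edge $i$ we construct a function $\psi_i$, smooth up to the edges, such that:

- $\psi_i=|z|^2$ near every corner;
- $\partial_r\psi_i\ge0$ on every edge other than the $i$-th;
- $d\psi_i\ne0$ off the corners.

First define it near $\partial B$ with $\partial_r\psi_i\ge0$, strictly so outside small corner neighbourhoods on whose closures $\psi_i=|z|^2$. Extend it to a Morse function in the interior. Join the finitely many interior critical points to the $i$-th edge by disjoint arcs. Precompose with an embedding $B\to B$ that is the identity outside thin neighbourhoods of the arcs and whose image misses the arcs. This standard device removes the critical points.

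For large $\Lambda$, the function $\zeta_i=e^{\Lambda\psi_i}$ satisfies
$$\Delta_V\zeta_i=\Lambda\zeta_i\big(\Delta_V\psi_i+\Lambda|\nabla\psi_i|^2\big)>0$$
on all of $B$, because $\Delta_V\psi_i>0$ near the corners. Average the family $(\zeta_i)$ to make it $\Gamma$-equivariant. This preserves the inequality and the signs of the normal derivatives. Near each corner, $\zeta_i$ remains a function of $|z|^2$ with positive derivative.

Choose also an invariant smooth function $\zeta_0\ge0$ equal to $|z|^2$ near the corners. For small $\eta'>0$, replace $Q^{-1}$ by
$$Q^{-1}+\eta'\Big(\zeta_0E_{\mathfrak s}+\sum_i\zeta_i\,\lambda_i\otimes\lambda_i\Big).$$
The inequality $\mathcal R_B>0$ persists. Condition (A3) holds because the $\lambda_i$ span $\mathfrak a$.

The cometric $q=a^{-1}$ now has the form
$$q=(Q_0|_{\mathfrak a})^{-1}+\sum_ju_j\,\lambda_{i(j)}\otimes\lambda_{i(j)}$$
with at most $m$ terms. The $u_j\ge0$ are the functions $\eta'\zeta_i$ and, if $N=0$, the functions $w_\pm$. Each satisfies $\partial_ru_j\ge0$ on every edge other than $i(j)$. This gives (A2).

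Finally, let $\xi\in\mathfrak a^*$. Since $a\le Q_0$, Cauchy–Schwarz gives
$$\begin{aligned}2\mathcal R_{\mathfrak a}(q\xi,q\xi)&=(\Delta_Vq)(\xi,\xi)-\sum_\alpha|(\partial_\alpha q)\xi|_a^2\\&\ge\sum_j\big(\Delta_Vu_j-m|\nabla u_j|^2\big)\,\xi(\lambda_{i(j)})^2.\end{aligned}$$
The perturbation changes $\nabla\log V$ by $O(\eta')$. For small $\eta'$, the coefficients coming from $w_\pm$ are therefore nonnegative by (14), and those coming from $\eta'\zeta_i$ are positive. By Lemma 2.1, $\mathcal R_{\mathfrak a}>0$. This proves Proposition 4.1. ∎

Propositions 3.1 and 4.1 prove Theorem A when there is a singular orbit.

## 5. Actions without singular orbits

Here we follow the harmonic-connection method of [GPT]. The quotient $B$ is a compact two-orbifold. Its orbifold fundamental group is trivial, because $M$ is simply connected and the orbits are connected. So $B$ is orientable and has positive orbifold Euler characteristic. Start with any $\Gamma$-invariant metric and solve $\Delta u=\kappa-\kappa_{\mathrm{avg}}$. Multiplying by $e^{2u}$ gives a $\Gamma$-invariant metric $\bar g$ with $\kappa>0$.

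Choose an invariant complement $\mathcal H$ to the orbits. Let $\vartheta$ be the $\mathfrak a$-valued one-form that vanishes on $\mathcal H$ and sends $Z^*$ to the $\mathfrak a$-component of $Z$. Then $d\vartheta$ descends to $B$.

For $0\ne\xi\in\mathfrak a^*$, the form $\xi\circ d\vartheta$ is not exact on $B$. Otherwise, subtracting a basic form from $\xi\circ\vartheta$ would give a closed nowhere vanishing one-form on the closed simply connected manifold $M$. Hence $\dim\mathfrak a\le1$.

By Hodge theory, we can change $\mathcal H$ equivariantly so that $d\vartheta$ is harmonic. If $\mathfrak a\ne0$, it is then a nonzero constant multiple of the area form.

Put $\bar g$ on $\mathcal H$ and the normal homogeneous metric induced by $\varepsilon^2Q_0$ on the orbits, and declare these orthogonal. Flows of invariant horizontal fields are equivariant, so they are isometries between orbits. The orbits are therefore totally geodesic. Locally each orbit is the product of a flat $\mathfrak a$-factor and an $\mathfrak s$-factor, and the latter has positive Ricci curvature by (8).

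In orthonormal frames adapted to $\mathcal H,\mathfrak s,\mathfrak a$, the canonical variation formulas [Bs, 9.70] give the Ricci matrix
$$\begin{pmatrix}\kappa+O(\varepsilon^2)&O(\varepsilon)&0\\O(\varepsilon)&\ge c\varepsilon^{-2}&O(\varepsilon^2)\\0&O(\varepsilon^2)&c'\varepsilon^2\end{pmatrix},\qquad c,c'>0,$$
with blocks of size zero omitted. The zero entries come from the harmonicity of $d\vartheta$. This matrix is positive definite for small $\varepsilon$, which completes the proof of Theorem A. ∎

## 6. Cohomogeneity three

We use Pao's actions [Pa]. For every knot in $S^3$ and all coprime $p,q\ge2$, there is a circle action on $S^4$ with orbit space $X\cong S^3$ whose nonprincipal orbits project onto that knot. The knot consists of two fixed points, joined by two arcs with isotropy $\mathbb Z_p$ and $\mathbb Z_q$.

Let $X_2$ be the double cover of $X$ branched along the knot.

**Proposition 6.1.** *If $p,q\ge3$ and the action preserves a metric with $\mathrm{Ric}\ge0$, then $\pi_1(X_2)$ has polynomial growth.*

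*Proof.* Lift the quotient length metric to $X_2$ and to its universal cover $\widetilde X$. This is a proper geodesic space. Call a point of $\widetilde X$ regular if it does not lie over the knot.

We first show, as in [GW, Lemma 2.3], that a minimizing geodesic between regular points contains only regular points. Suppose not, and consider its first nonregular point. The incoming segment, projected to $X$, lifts to a horizontal geodesic of $S^4$. By the slice theorem, small balls about the point are $(1+o(1))$-bi-Lipschitz to balls in the tangent cone. So minimality requires a direction at distance $\pi$ from the incoming one.

Over a fixed point, the space of directions is the double cover of $S^3/S^1$ branched at its two poles. This is a surface of revolution with meridians of length $\pi/2$. Its diameter is at most $\pi/2$, a contradiction.

Over the $\mathbb Z_p$-arc, the space of directions is the spherical suspension of a circle of length $4\pi/p<2\pi$. Only its two poles are at distance $\pi$. So the lifted geodesic is tangent to the fixed set of $\mathbb Z_p$. That set is totally geodesic, so it contains the whole segment, again a contradiction. The $\mathbb Z_q$-arc is treated in the same way.

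Give the regular part of $\widetilde X$ the measure $\mathfrak m=\ell\,d\mathrm{vol}$, where $\ell$ is the length of the corresponding orbit. This measure is invariant under the deck group.

Fix a regular point $x$. In polar coordinates about $x$, the density of $\mathfrak m$ is a constant multiple of the Jacobian $j(t,u)$ of the normal exponential map of the corresponding orbit in $S^4$. Along the interior of a minimizing geodesic there are no conjugate points, so $j>0$ there. The tubes about the orbit are three-dimensional, so the traced Riccati equation and $\mathrm{Ric}\ge0$ show that $j^{1/3}$ is concave in $t$. Hence $j\le C(1+t)^3$, uniformly in $u$. Every regular point is reached by such a geodesic, so
$$\mathfrak m(B_R(x))\le C(1+R)^4.$$

We finish with Milnor's packing argument. The deck translates of a small ball about $x$ are disjoint and have equal positive measure. The translates by words of length at most $R$ lie in $B_{C(1+R)}(x)$. So there are $O(R^4)$ such group elements. ∎

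*Proof of Theorem B.* Take the connected sum of two trefoils and any coprime $p,q\ge3$. Then $X_2$ is a connected sum of two lens spaces, and $\pi_1(X_2)=\mathbb Z_3*\mathbb Z_3$. This group has exponential growth. By Proposition 6.1, the action preserves no metric with $\mathrm{Ric}\ge0$. ∎
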